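\documentclass[a4paper,reqno,10pt,oneside]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{cla}{Step}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\oV}{\overline{V}}
\newcommand{\de}{\,\mathrm{d}}
\newcommand{\mean}[3]{\langle #1\rangle^{#2}_{#3}}
\numberwithin{equation}{section}

\title[Classification of radial sign-changing solutions]{Classification of radial sign-changing solutions to the fractional Lane--Emden problem in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine all radial solutions of
\[
\begin{cases}
(-\Delta)^s u=|u|^{p-1}u &\text{in } B,\\
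u=0 &\text{in }\R^n\setminus B,
\end{cases}
\]
where $s\in(0,1)$, $B$ is a ball and $n$ exceeds a constant depending only on $s$. For every subcritical exponent $p>1$ and every integer $k\geq 0$ there is, up to sign, exactly one radial solution with $k$ nodes, and there are no other nontrivial radial solutions. This solution is radially nondegenerate, its radial Morse index is $k+1$, and its nodes are simple. In particular, the least energy radial sign-changing solution is unique up to sign and has one node in the whole subcritical range.
\end{abstract}

\maketitle

\section{Introduction}
Let $s\in(0,1)$, let $n>2s$ and let $B$ be the unit ball of $\R^n$. We are concerned with the radial solutions of
\begin{equation}\label{LE}
\begin{cases}
(-\Delta)^s u=|u|^{p-1}u &\text{in } B,\\
u=0 &\text{in }\R^n\setminus B,
\end{cases}
\end{equation}
where $1<p<2^*_s-1$ and $2^*_s:=\frac{2n}{n-2s}$. A \emph{node} of a radial function is a zero of its profile in $(0,1)$.

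\medskip
For the Laplacian these solutions are completely understood. Each of them is a rescaled piece of the solution of a single initial value problem, so for every $k$ there is exactly one pair $\pm u$ with $k$ nodes (see e.g.\ \cite{NN}). When $s<1$ there is no initial value problem, and it is not even clear that the number of nodes is a meaningful label.

The known uniqueness theorems concern positive solutions. Frank and Lenzmann \cite{FL} and Frank, Lenzmann and Silvestre \cite{FLS} treated ground states of the fractional Schr\"odinger equation, and Jiang, Zeng and Zhou \cite{JZZ} recently dealt with all its positive solutions on the line. For \eqref{LE}, ground states are unique by the work of DelaTorre and Parini \cite{DP} and of Fall and Weth \cite{FW2}. Uniqueness among all positive solutions was proved for $n=1$ in \cite{FW1}, for $s$ or $p$ close to $1$ in \cite{DIS}, and for slightly subcritical $p$ in \cite{DMIS}. The arguments for ground states rest on the monotonicity of the potential $p|u|^{p-1}$ of the linearized equation. This is lost as soon as $u$ has a node.

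Radial sign-changing solutions were studied by Cora and Iacopetti \cite{CI1,CI2}, who considered those of least energy. In \cite{CI2} they showed that, for slightly subcritical $p$, these solutions change sign at most twice, and that for $s>\frac12$ they form a tower of bubbles. They obtained exactly one change of sign when $s$ is near $1$, or when the solution lies on a family depending continuously on $s$. Uniqueness, exponents far from the critical one, and solutions of higher energy were left open.

\medskip
We prove that in high dimensions the classical picture holds in full. A radial solution $u$ is called \emph{radially nondegenerate} if $(-\Delta)^s-p|u|^{p-1}$, with zero exterior condition, has no nontrivial radial function in its kernel. Its \emph{radial Morse index} is the number of negative radial eigenvalues of this operator.

\begin{theorem}\label{mainteo}
Let $s\in(0,1)$. There exists $n_0=n_0(s)$ such that the following holds for all $n\geq n_0$, all $p\in(1,2^*_s-1)$ and all integers $k\geq0$.
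\begin{itemize}
\item[(i)] Problem \eqref{LE} has exactly one radial solution $u_{k,p}$ which is positive at the origin and has exactly $k$ nodes. Every nontrivial radial solution is one of the functions $\pm u_{k,p}$.
\item[(ii)] The nodes of $u_{k,p}$ are simple, and $u_{k,p}/(1-|x|)^s$ does not vanish on $\partial B$.
\item[(iii)] $u_{k,p}$ is radially nondegenerate and has radial Morse index $k+1$.
\item[(iv)] The map $p\mapsto u_{k,p}\in C(\overline B)$ is continuous.
\end{itemize}
\end{theorem}

\begin{corollary}\label{cor}
If $n\geq n_0(s)$ and $1<p<2^*_s-1$, the least energy radial sign-changing solutions of \eqref{LE} are $\pm u_{1,p}$. In particular they change sign exactly once.
\end{corollary}

The point of Theorem \ref{mainteo} is that $n_0$ depends neither on $k$ nor on $p$. One dimension thus works both for towers with arbitrarily long necks and for solutions with arbitrarily many oscillations. The constant $n_0$ comes from a compactness argument and is not explicit. We do not know whether the theorem holds for all $n\geq2$.

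\medskip
The heart of the proof is nondegeneracy. When $n$ is large, $p$ is close to $1$, so on the scale of one oscillation a solution is close to a solution of a linear equation with constant coefficients. This alone is not sufficient. A potential which is locally almost constant can be in parametric resonance over many oscillations, and $p|u|^{p-1}$ oscillates precisely at the resonant frequency. We therefore compare an element $w$ of the kernel with the exact solution $z$ of the linearized equation generated by dilations. We measure by a single number $D$ how far $w$ is from a slowly modulated multiple of $z$. Using a conserved flux, we show that $D=o(D)$, so that $w=0$. In the necks between two bubbles the limit equation degenerates, and there we use a maximum principle instead.

Several tools are borrowed. The cylindrical formulation and the use of Hamiltonians and Wronskians for it come from \cite{DPGW,Ao}; see also \cite{CS,FLS}. The Wiener--Hopf factorization in Lemma \ref{liouville} follows Kwa\'snicki \cite{Kw}. The vanishing of the boundary derivative of kernel elements is also used in \cite{DP,FW1,FW2}. Continuation from $p=1$ goes back to \cite{Lin,BBGV}, and improving an estimate by compactness is in the spirit of \cite{AL}.

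\medskip
The paper is organized as follows. Section 2 contains the notation and the linear tools. In Section 3 we describe all radial solutions as $n\to\infty$, and in Section 4 we prove that they are nondegenerate. In Section 5 we count nodes and prove Theorem \ref{mainteo} and Corollary \ref{cor}.

\section{Notation and preliminary results}
The number $s$ is fixed. Unless otherwise stated, $c$ and $C$ are positive constants independent of $n$, of $p$ and of the solution.

\subsection{Functional setting, cylindrical variables}
Solutions of \eqref{LE} are weak solutions in the space $X^s_0(B)$ of the functions of $H^s(\R^n)$ vanishing outside $B$, whose scalar product is denoted by $(\cdot,\cdot)_s$. They are bounded, since $p$ is subcritical. We use the following estimates from \cite{RS}. If $(-\Delta)^sy$ is bounded, then $y$ is $C^\alpha$ in the interior for $\alpha<2s$. If it is $C^\alpha$, then $y$ is $C^{\alpha+2s}$ in the interior (for non-integer orders). If $(-\Delta)^sy$ is bounded in a ball and $y=0$ outside, then $y\in C^s$ and $y/\mathrm{dist}^s$ is H\"older continuous up to the boundary.

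It is convenient to multiply the nonlinearity by a constant $\lambda>0$ and to allow $p=1$. We set
\[
\gamma:=\frac{n-2s}{2},\qquad \sigma:=2s-(p-1)\gamma\in(0,2s],\qquad \beta:=\frac{\sigma}{p-1}\quad(\text{if }p>1).
\]
Notice that $p-1<2s/\gamma$. If $u$ is a radial solution, then $v(t):=e^{\gamma t}u(e^t)$ satisfies
\begin{equation}\label{cyl}
Pv=\lambda e^{\sigma t}|v|^{p-1}v\quad\text{in }(-\infty,0),\qquad v=0\quad\text{in }[0,\infty),
\end{equation}
where $P$ is the Fourier multiplier with symbol (see \cite{DPGW,Ao})
\[
\Theta(\xi)=4^s\frac{\Gamma(\frac{\gamma+i\xi}2+s)\,\Gamma(\frac{\gamma-i\xi}2+s)}{\Gamma(\frac{\gamma+i\xi}2)\,\Gamma(\frac{\gamma-i\xi}2)}.
\]
For $p=1$, \eqref{cyl} is an eigenvalue problem in $H^s(\R)$, and we consider it for all real $\gamma$. A \emph{solution of \eqref{cyl}} is either such an eigenfunction or the transform of a nontrivial radial solution. It is bounded and tends to $0$ at $-\infty$. In the second case $v$ and $v'$ are $O(e^{\gamma t})$.

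The zeros $\pm i(\gamma+2j)$ and the poles $\pm i\nu_j$ of $\Theta$ interlace, where $\nu_j:=\gamma+2s+2j$. Expanding in partial fractions we get
\begin{equation}\label{kernel}
Py(t)=\Theta(0)y(t)+P.V.\int_\R (y(t)-y(\tau))K(t-\tau)\de\tau,\qquad K(t)=\sum_{j\geq0}\alpha_je^{-\nu_j|t|},\quad\alpha_j>0.
\end{equation}
For every fixed $\theta<1$, Stirling's formula gives
\begin{equation}\label{stirling}
\Theta(\xi)=(\gamma^2+\xi^2)^s\big(1+O(\gamma(\gamma+|\xi|)^{-2})\big)\qquad\text{if }|\mathrm{Im}\,\xi|\leq\theta\gamma+|\mathrm{Re}\,\xi|.
\end{equation}
We move the Fourier inversion integral to the boundary of this region. Denoting by $C_{1,s}|t|^{-1-2s}$ the kernel of $(-\partial^2)^s$, we obtain, for every $\theta<1$ and $i=0,1,2$,
\begin{equation}\label{Kbounds}
|K^{(i)}(t)|\leq \frac{C_\theta\, e^{-\theta\gamma|t|}}{|t|^{1+2s+i}},\qquad
\Big|K(t)-\frac{C_{1,s}}{|t|^{1+2s}}\Big|\leq C\gamma^{1+s}|t|^{-s}\quad\text{if }\gamma|t|\leq1.
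\end{equation}

\subsection{Hamiltonian, flux, maximum principle}
The left and right \emph{means} of a function $y$ at $t$ are the numbers
\[
\mean{y}{\pm}{t}(\nu):=\nu\int_0^\infty e^{-\nu\tau}y(t\pm\tau)\de\tau,\qquad \nu\geq\gamma .
\]
For a solution $v$ and $t<0$ we put $\F:=\frac{\lambda}{p+1}e^{\sigma t}|v|^{p+1}$ and
\[
H(t):=\F(t)-\frac{\Theta(0)}2v(t)^2+\int_{-\infty}^t\!\int_t^\infty K'(\tau'-\tau)\,(v(\tau)-v(t))(v(\tau')-v(t))\de\tau'\de\tau .
\]
The double integral equals $-\sum_j\frac{\alpha_j}{\nu_j}(\mean{v}{-}{t}(\nu_j)-v(t))(\mean{v}{+}{t}(\nu_j)-v(t))$. Differentiating term by term, we see that its derivative is $v'(\Theta(0)v-Pv)$. Hence
\begin{equation}\label{ham}
H(t)=\sigma\int_{-\infty}^t\F\de\tau\geq0 .
\end{equation}
The \emph{flux} of two functions is
\[
\Omega(y,z;t):=\int_{-\infty}^t\!\int_t^\infty K(\tau'-\tau)\big(y(\tau)z(\tau')-z(\tau)y(\tau')\big)\de\tau'\de\tau,
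\]
and it satisfies $\partial_t\Omega=zPy-yPz$.

\begin{lemma}\label{MP}
Let $\eta>0$, let $\gamma$ be large and let $-\infty\leq a<b\leq0$. Let $y$ be continuous near $[a,b]$ and solve $Py=Vy$ in $(a,b)$, where $0\leq V\leq(1-\eta)\Theta(0)$. If $a=-\infty$, assume that $y\to0$ at $-\infty$ and regard the means at $a$ as zero.
\begin{itemize}
\item[(i)] If all the means $\mean{y}{-}{a}$, $\mean{y}{+}{b}$ are nonnegative, then $y\geq0$ in $(a,b)$. If moreover those at one endpoint are positive, then $y>0$ in $(a,b)$. In this case, if $b=0$ and $y=0$ in $[0,\infty)$, then $y/|t|^s$ has a positive limit as $t\to0^-$.
\item[(ii)] If $|\mean{y}{-}{a}|\leq M_a$ and $|\mean{y}{+}{b}|\leq M_b$, then $|y(t)|\leq M_ae^{-c\gamma(t-a)}+M_be^{-c\gamma(b-t)}$ in $(a,b)$, where $c=c(\eta)>0$.
\end{itemize}
\end{lemma}
\begin{proof}
Letting $\nu\to\infty$ shows that $y\geq0$ at the endpoints. By \eqref{kernel}, for $t\in(a,b)$ the integral $\int_{\R\setminus(a,b)}K(t-\tau)y(\tau)\de\tau$ is a positive combination of the means. So $y\mathbf 1_{(a,b)}$ is a supersolution of $P-V$ with zero exterior data, and it is a strict one in the second case. Evaluating at a minimum point gives the first two claims. The third is Hopf's lemma, whose usual barrier $|t|^s$ works by \eqref{Kbounds}.

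For (ii), choose $c$ so that $\Theta(ic\gamma)>(1-\eta)\Theta(0)$, which is possible by \eqref{stirling}. The right-hand side $h$ is then a supersolution with $\mean{h}{-}{a}\geq M_a$ and $\mean{h}{+}{b}\geq M_b$. The previous argument applies to $h\pm y$.
\end{proof}

\subsection{Limit problems}\label{limits}
For $m\in[0,1]$ let $P_m:=(m^2-\partial^2)^s$. We call $y$ \emph{$m$-tempered} if, for some $\theta<1$,
\begin{equation}\label{tempered}
y=A_1'+A_0,\qquad |A_1(x)|\leq C(1+|x|)e^{\theta m|x|},\qquad |A_0(x)|\leq Ce^{\theta m|x|}.
\end{equation}
The distribution $P_my$ is then defined by duality, after one integration by parts. When $m=0$, this class contains oscillating functions of linear growth.

Consider sequences $\gamma_j\to\infty$, $\Lambda_j\geq\gamma_j$ and $t_j\leq0$ with $m_j:=\gamma_j/\Lambda_j\to m$ and $\ell_j:=\Lambda_j|t_j|\to\ell\in[0,\infty]$. In the variable $x=\Lambda_j(t-t_j)$, the operator $\Lambda_j^{-2s}P$ tends to $P_m$ by \eqref{stirling}. By \eqref{Kbounds}, it differs locally from $(-\partial^2)^s$ by a bounded constant and a convolution with a kernel $O(|x|^{-s})$. Again by \eqref{Kbounds}, the far part of a function satisfying \eqref{tempered} with $m_j$ contributes a uniformly smooth term. Hence the estimates of \cite{RS} hold uniformly, and we have the following \emph{compactness principle}.

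Suppose that $y_j$ satisfies \eqref{tempered} with $m_j$ and fixed $C,\theta$, and vanishes for $x\geq\ell_j$. Suppose that $y_j$ and $\Lambda_j^{-2s}(Py_j)\mathbf 1_{\{x<\ell_j\}}$ are uniformly bounded on each compact set, for large $j$. Then a subsequence converges to an $m$-tempered function, locally uniformly and in $C^\alpha_{loc}(-\infty,\ell)$ for $\alpha<\min\{1,2s\}$. The equation passes to the limit and, if $\ell<\infty$, so does the boundary value of $y_j/(\ell_j-x)^s$.

\begin{lemma}\label{liouville}
Let $E>0$ and $\kappa^2:=m^2-E^{1/s}$. Let $y$ be locally bounded and $m$-tempered.
\begin{itemize}
\item[(i)] If $P_my=Ey$ in $\R$, then $y''=\kappa^2y$.
\item[(ii)] If $P_my=Ey$ for $x<\ell$ and $y=0$ for $x\geq\ell$, then $y$ is a multiple of $F(\ell-x)$. Here $F=F_0-G$ in $(0,\infty)$, where $F_0\not\equiv0$, $F_0''=\kappa^2F_0$, and $G$ is completely monotone and tends to $0$ at infinity. Moreover $F(d)/d^s$ has a positive limit as $d\to0$, and the zeros of $F$ in $(0,\infty)$ are simple. If $\kappa^2\geq0$, then $\inf F'>0$.
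\end{itemize}
\end{lemma}
\begin{proof}
The function $\phi(\zeta):=(\kappa^2-\zeta^2)/((m^2-\zeta^2)^s-E)$ is holomorphic and zero-free outside $\pm[m,\infty)$, and it has polynomial growth.

(i) If $m>0$, we apply the multiplier $\phi(\partial)$ to the equation. If $m=0$, the Fourier transform of $y$ is supported in $\{0,\pm i\kappa\}$. Then \eqref{tempered} leaves only combinations of $1$, $e^{\pm\kappa x}$ and $xe^{\pm\kappa x}$, and the equation excludes $1$ and $xe^{\pm\kappa x}$.

(ii) For $\nu>m$ let $\eta(\nu):=1-\frac1\pi\arg((\nu^2-m^2)^se^{i\pi s}-E)\in(0,1-s)$. The exponential representation of $\phi$ through its argument on the cuts gives, as in \cite{Kw},
\[
\phi(\zeta)=\phi_+(\zeta)\phi_+(-\zeta),\qquad
\phi_+(\zeta):=c_0\exp\int_m^\infty\Big(\frac1{1+\nu}-\frac1{\zeta+\nu}\Big)\eta(\nu)\de\nu,\quad c_0>0 .
\]
The function $\phi_+$ is holomorphic and zero-free outside $(-\infty,-m]$. It preserves the upper half-plane, is positive on $[-m,\infty)$, and is asymptotic to a positive multiple of $\zeta^{1-s}$ at infinity.

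We use the variable $d=\ell-x$ and denote two-sided Laplace transforms by a hat. The distribution $g:=(P_m-E)y$ is supported in $\{d\leq0\}$, and
\[
\frac{(\kappa^2-\zeta^2)\,\hat y(\zeta)}{\phi_+(\zeta)}=\phi_+(-\zeta)\,\hat g(\zeta).
\]
If $m>0$, the two sides are holomorphic in overlapping half-planes, so they define an entire function of polynomial growth. If $m=0$, they have the same distributional boundary values on $i\R\setminus\{0\}$, so they define a rational function whose only possible pole is $0$. In this case \eqref{tempered} gives $g=O(|d|^{-2s})$ as $d\to-\infty$. Hence $\hat g=o(1/|\zeta|)$ as $\zeta\to0^-$, and there is no pole. In both cases $|y|\leq Cd^s$ near $0$, so the left-hand side is bounded as $\zeta\to+\infty$. It is therefore constant.

Thus $y$ is a multiple of the function $F$ with $\hat F=\phi_+(\zeta)/(\zeta^2-\kappa^2)$, which behaves like a positive multiple of $d^s$ at $0$. Inverting the transform, $F=F_0-G$ with
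\[
F_0(d)=\frac{\phi_+(\kappa)e^{\kappa d}-\phi_+(-\kappa)e^{-\kappa d}}{2\kappa},\qquad
G(d)=\frac1\pi\int_m^\infty\frac{\mathrm{Im}\,\phi_+(-\nu+i0)}{\nu^2-\kappa^2}e^{-\nu d}\de\nu,
\]
with the obvious meaning if $\kappa=0$. If $\kappa^2\geq0$, then $F'\geq F_0'$, which is bounded below by a positive constant.

If $\kappa^2<0$, after rescaling $F=\sin(d+\vartheta)-G$, where $\vartheta=\arg\phi_+(i|\kappa|)\in(0,\frac\pi2)$ and $G(0)=\sin\vartheta$. At a double zero $d$ we would have $\sin(d+\vartheta)=G>0$ and $\cos(d+\vartheta)=G'$. We cannot have $d<\pi-\vartheta$, since $F$ is strictly concave in that range and $F(0)=0$. So $d>1$, and the convexity of $G$ gives $G+|G'|\leq G(0)<1$. This contradicts $G^2+(G')^2=1$.
\end{proof}

\section{Asymptotic analysis of radial solutions as $n\to\infty$}
In this section and in the next one we consider an arbitrary sequence of solutions of \eqref{cyl} with $\gamma\to\infty$. We omit the index and pass to subsequences freely. No assumption is made on $p$, on the energy or on the number of nodes. Hence every property which we prove for large terms of the sequence holds for all solutions with $\gamma\geq\gamma_0(s)$.

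Fix $0<\theta_0<\theta_1<1$ with $\theta_0^2>1-50^{-1/s}$. We define the local amplitude $N$ and the local frequency $\Lambda$ by
\[
N(t):=\max_\tau|v(\tau)|e^{-\theta_0\gamma|t-\tau|},\qquad \oV:=\lambda e^{\sigma t}N^{p-1},\qquad \Lambda:=\max\{\gamma,\oV^{1/2s}\},\qquad \rho:=\frac{\oV}{\Theta(0)} .
\]
Since $\sigma+(p-1)\gamma=2s$, the function $\log\oV$ is $2s$-Lipschitz and $\log\Lambda$ is $1$-Lipschitz. Both therefore vary slowly on the scale $1/\gamma$. Moreover $\oV\to0$ at $-\infty$.

A \emph{gap} is a connected component $(a,b)$ of $\{t<0\,;\,\rho<\frac12\}$ of length greater than $1$. It is \emph{initial} if $a=-\infty$, \emph{final} if $b=0$, and \emph{interior} otherwise. Lemma \ref{MP} applies in each gap, so $(-\infty,0)$ is not a gap. We denote by $\A$ the complement of the gaps in $(-\infty,0)$. It is bounded, and $\rho\geq\frac1{15}$ in $\A$.

To \emph{blow up at $t_*$} means to use the variable $x=\Lambda(t_*)(t-t_*)$, with $m$ and $\ell$ as in Section \ref{limits}. We put $E:=\lim\oV(t_*)/\Lambda(t_*)^{2s}$, so that $m=1$ or $E=1$. Since $p\to1$, the compactness principle gives
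\[
v/N(t_*)\to v_\infty,\qquad P_mv_\infty=Ev_\infty\quad\text{for }x<\ell .
\]
By bootstrap, the convergence holds in $C^{1}_{loc}(-\infty,\ell)$. Setting $\omega(t):=\min\{1,\Lambda(t)|t|\}^{1-s}$, the same estimates and \eqref{Kbounds} yield, for $t<0$,
\begin{equation}\label{basic}
\omega|v'|\leq C\Lambda N,\qquad\qquad H\leq C\Lambda^{2s}N^2\quad\text{if }\Lambda|t|\geq\tfrac12 .
\end{equation}
Moreover $H/(\Lambda^{2s}N^2)(t_*)$, as a function of $x$, converges to the Hamiltonian of $v_\infty$. This limit is constant by \eqref{ham}.

\begin{proposition}\label{nontrivial}
If $t_*\leq0$ and $\rho(t_*)\geq\frac1{30}$, then $v_\infty\not\equiv0$.
\end{proposition}
\begin{proof}
Let $\tau$ attain the maximum in the definition of $N(t_*)$. Then
\begin{equation}\label{descent}
N(t)=|v(\tau)|e^{-\theta_0\gamma|t-\tau|}\qquad\text{for $t$ between $\tau$ and $t_*$}.
\end{equation}
It suffices to prove that $\gamma|t_*-\tau|$ is bounded and, if $m=0$, that the limit Hamiltonian is positive.

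We first show that $\rho(\tau)\geq\frac1{50}$. If $\tau\geq t_*$ or $\sigma\leq(p-1)\theta_0\gamma$, then $\oV(\tau)\geq\oV(t_*)$ by \eqref{descent}. Otherwise $\oV$ is increasing. In this case, if $\rho(\tau)<\frac1{50}$, there is $b\in(\tau,t_*)$ with $\rho(b)=\frac1{40}$ and $b-\tau\geq c$. Lemma \ref{MP}(ii) in $(-\infty,b)$ gives $|v(\tau)|\leq CN(b)$, which contradicts \eqref{descent}.

Now we blow up at $\tau$. The limit has modulus $1$ at $x=0$ and is described by Lemma \ref{liouville}.

Suppose that $m>0$ at $\tau$. Then $|\mathrm{Re}\,\kappa|<\theta_0m$ by the choice of $\theta_0$, so the limit is not $O(e^{-\theta_0m|x|})$ on any half-line contained in $(-\infty,\ell)$. By \eqref{descent}, $\gamma|t_*-\tau|$ is bounded. The limit at $t_*$ is then a nonzero multiple of a translate of the limit at $\tau$.

Suppose that $m=0$ at $\tau$. The limit is a sinusoid, or is asymptotic to one. Its Hamiltonian $H_\infty$ is positive, because at a zero of a sinusoid the left and right means have opposite signs. For fixed $L$, \eqref{ham} shows that $H$ varies by $o(\Lambda(\tau)^{2s}N(\tau)^2)$ on $\{\gamma|t-\tau|\leq L\}$. Thus
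\[
H(t)\geq\tfrac12H_\infty\Lambda(\tau)^{2s}N(\tau)^2
\]
at the points of this set with $\Lambda|t|\geq\frac12$. By \eqref{basic}, $N(t)/N(\tau)$ is bounded below there, independently of $L$. So \eqref{descent} again shows that $\gamma|t_*-\tau|$ is bounded. The displayed inequality then shows that the limit at $t_*$ has positive Hamiltonian.
\end{proof}

The next lemma says that a solution can decay exponentially only if $p$ is very close to the critical exponent.

\begin{lemma}\label{decay}
Let $t_*\in\A$. If $\kappa^2>0$ and $v_\infty$ is unbounded as $x\to-\infty$, then $\sigma\to0$. In particular $p>1$ and $\beta\to0$.
\end{lemma}
\begin{proof}
Here $m=1$ and $\lim\rho(t_*)<1$. For a small fixed $\delta>0$ and $a:=t_*-\delta$, we have $\frac1{30}\leq\rho\leq1-\delta$ in $[a,t_*]$. Lemma \ref{MP}(ii) gives $|v(t)|\leq CN(a)e^{-c\gamma(t-a)}+CN(t_*)$ in this interval. Since $v_\infty$ is unbounded, $N(t_*)\leq N(a)e^{-c\gamma\delta}$. By Proposition \ref{nontrivial} at $a$, \eqref{ham} and \eqref{basic},
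\[
c'\sigma\gamma^{2s-1}N(a)^2\leq H(a)\leq H(t_*-1/\gamma)\leq C\gamma^{2s}N(t_*)^2 .
\]
So $\sigma$ is exponentially small, and $\beta=\sigma\gamma/(2s-\sigma)\to0$.
\end{proof}

For $p>1$ we set
\[
z:=v'+\beta v,\qquad V:=p\lambda e^{\sigma t}|v|^{p-1}.
\]
Differentiating \eqref{cyl} and using $\sigma+\beta=p\beta$, we get $Pz=Vz$ in $(-\infty,0)$. For $p=1$ the function $\oV$ is increasing, so the only gap is the initial one.

\begin{lemma}\label{gaps}
Let $(a,b)$ be a gap and let $\kappa:=(1-2^{-1/s})^{1/2}$.
\begin{itemize}
\item[(i)] If $a>-\infty$, then $\beta\to0$ and the limit at $a$ is a nonzero multiple of $e^{-\kappa x}$. If $b<0$, then $\ell=\infty$ at $b$ and the limit there is a nonzero multiple of $e^{\kappa x}$.
\item[(ii)] At these endpoints, $\mean{v}{-}{a}/v(a)\geq\frac12$ and $\mean{v}{+}{b}/v(b)\geq\frac12$ for all $\nu\geq\gamma$. If $p>1$, the same holds for $z$.
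\item[(iii)] If the gap is initial or final, $v$ does not vanish in it. If it is final, $v/|t|^s$ has a nonzero limit at $0$. If it is interior, $z$ does not vanish in $[a,b]$, and $v$ has exactly one zero there, which is simple.
\end{itemize}
\end{lemma}
\begin{proof}
(i) By Lemma \ref{MP}(ii),
\begin{equation}\label{ingap}
|v(t)|\leq CN(a)e^{-c\gamma(t-a)}+CN(b)e^{-c\gamma(b-t)}\qquad\text{in }(a,b),
\end{equation}
where the first term is absent if $a=-\infty$ and the second if $b=0$. In an interior gap $\oV(a)=\oV(b)$, that is, $N(b)=e^{-\beta(b-a)}N(a)$. So the limit at $a$ is bounded for $x>0$. It is therefore a multiple of $e^{-\kappa x}$, and $\beta\to0$ by Lemma \ref{decay}. Then \eqref{ingap} shows that the limit at $b$ is bounded for $x<0$. This excludes the function $F$ of Lemma \ref{liouville} and leaves only $e^{\kappa x}$.

(ii) By (i), $z(a)\sim-\kappa\gamma v(a)$ and $z(b)\sim(\kappa\gamma+\beta)v(b)$. The functions $v$ and $z$, divided by their values at the endpoint, converge to $e^{\mp\kappa x}$. By \eqref{basic} they are dominated by $Ce^{\theta_1|x|}/\omega$. Hence their normalized means equal $\nu/(\nu-\kappa\gamma)+o(1)$, uniformly in $\nu\geq\gamma$.

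(iii) For initial and final gaps we apply Lemma \ref{MP}(i). Let the gap be interior and suppose that $v(a),v(b)>0$. Then $v>0$ in $[a,b]$. By \eqref{ingap} and $\beta\to0$, its minimum $v(t_0)$ is $o(\min\{v(a),v(b)\})$. By (ii), all the left and right means of $v$ at $t_0$ exceed $v(t_0)$. Since also $\F(t_0)<\frac12\Theta(0)v(t_0)^2$, we get $H(t_0)<0$, against \eqref{ham}.

The same argument applies to $-v$, so $v(a)v(b)<0$ and hence $z(a)z(b)>0$. By Lemma \ref{MP}(i), $z$ does not vanish in $[a,b]$. Finally, $(e^{\beta t}v)'=e^{\beta t}z$.
\end{proof}

\begin{proposition}\label{simple}
If $\gamma\geq\gamma_0(s)$, every solution of \eqref{cyl} has a finite number $k$ of zeros in $(-\infty,0)$. They are simple, $v/|t|^s$ has a nonzero limit at $0$, and $\Lambda\leq C(\gamma+k)$ in $(-\infty,0]$. If $v$ is the transform of a radial solution $u$, then $u(0)\neq0$.
\end{proposition}
\begin{proof}
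In the gaps we use Lemma \ref{gaps}. In $\A$, a double zero or a vanishing boundary value of $v/|t|^s$ would pass to the limit $v_\infty$. This is excluded by Proposition \ref{nontrivial} and Lemma \ref{liouville}. In particular, zeros do not accumulate at $0$.

If $m=0$, then $v_\infty$ changes sign in $(-10,0)$. Hence there is $C_0$ such that $v$ vanishes in $(t-10/\Lambda(t),t)$ whenever $\Lambda(t)\geq C_0\gamma$. Since $\log\Lambda$ is $1$-Lipschitz, the bound on $\Lambda$ follows.

If $u(0)=0$, then $0=(-\Delta)^su(0)$ is a nonzero multiple of $\int_\R e^{-\nu_0t}v\de t$. This integral does not vanish, by Lemma \ref{gaps}(ii),(iii) applied to the initial gap.
\end{proof}

\section{Nondegeneracy of radial solutions}
In this section $p>1$. We first need two properties of $z$. The first is that it is nowhere negligible in $\A$. The second is that it oscillates enough to have a small primitive. We define
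\[
M(t):=\max_{\tau\leq0}\,\omega(\tau)|z(\tau)|e^{-\theta_1\gamma|t-\tau|},\qquad Z(t):=\int_{-\infty}^te^{2\gamma(\tau-t)}z(\tau)\de\tau,
\]
so that $z=Z'+2\gamma Z$. Here $\omega z$ is continuous up to $0$: indeed, by the scaled interior estimates, $v'\sim-s|t|^{s-1}\lim v/|t|^s$. By \eqref{basic},
\begin{equation}\label{Mupper}
M\leq C(\Lambda+\beta)N,\qquad |Z|\leq CM/\gamma .
\end{equation}

\begin{lemma}\label{primitive}
The function $Q(t):=\int_{-\infty}^te^{2\gamma(\tau-t)}v(\tau)\de\tau$ satisfies $|Q|\leq CW$, where $W:=N\big(\frac1\Lambda+\frac{p-1}\gamma\big)$.
\end{lemma}
\begin{proof}
Clearly $|Q|\leq CN/\gamma$ and $|Q'|\leq CN$. Suppose that $S:=\sup|Q|/W\to\infty$. We choose $t_*\leq0$ with $|Q(t_*)|\geq\frac12SW(t_*)$ and blow up at $t_*$. Since $S\leq C\Lambda(t_*)/\gamma$, we have $m=0$ and $E=1$. In the variable $x$, the function $Q/(SW(t_*))$ has local Lipschitz constant $O(1/S)$. It therefore converges to a nonzero constant.

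For $t<0$, $PQ(t)=\int_{-\infty}^te^{2\gamma(\tau-t)}\lambda e^{\sigma\tau}|v|^{p-1}v\de\tau$. In the integrand we replace $|v(\tau)|^{p-1}$ by $N(t)^{p-1}$. We use the inequality $|q|\,\big||q|^{p-1}-1\big|\leq C(p-1)(1+|q|^{1+\delta})$, valid for a small fixed $\delta$, with $q=v(\tau)/N(t)$. Integrating by parts, we obtain
\[
\frac{PQ(t)}{\oV(t)}=Q(t)-\sigma\int_{-\infty}^te^{(2\gamma+\sigma)(\tau-t)}Q(\tau)\de\tau+O\Big(\frac{(p-1)N(t)}\gamma\Big)=Q(t)+o(SW(t)).
\]
So the limit constant solves $P_0y=y$ in a half-line, which is absurd.
\end{proof}

\begin{lemma}\label{zlemma}
Let $t_*\in\A$. Then $z/M(t_*)$ converges locally uniformly in $\{x<\ell\}$ to an analytic function $z_\infty\not\equiv0$, and $z_\infty''=\kappa^2z_\infty$ if $\ell=\infty$. Moreover $|Z|\leq CM/\Lambda$ in $\R$.
\end{lemma}
\begin{proof}
The function $z/((\Lambda+\beta)N)(t_*)$ converges to $\alpha v_\infty'+(1-\alpha)v_\infty$, where $\alpha=\lim\Lambda/(\Lambda+\beta)$. If this limit is not zero, then $M(t_*)$ is comparable to $(\Lambda+\beta)N(t_*)$ by \eqref{Mupper}, and the first claim follows.

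Otherwise $\ell=\infty$ and $v_\infty$ is a multiple of $e^{-\kappa x}$, with $\kappa=\lim\beta/\Lambda\geq0$. In particular $m=1$. By Lemma \ref{decay}, $\kappa=0$. Thus $v_\infty$ is constant and $\beta=o(\gamma)$, so that $p-1\geq s/\gamma$. Since $(p+1)\beta-\sigma=2\beta$,
\[
\Omega(z,v;t_*)=(p-1)\int_{-\infty}^{t_*}\lambda e^{\sigma t}|v|^{p-1}vz\de t=(p-1)\Big(\F(t_*)+2\beta\int_{-\infty}^{t_*}\F\de t\Big)\geq c\gamma^{2s-1}N(t_*)^2 .
\]
By the H\"older estimates for $v$ and $z$, the left-hand side is at most $C\gamma^{2s-1}N(t_*)M(t_*)$. Hence $M(t_*)\geq cN(t_*)$.

Let $\tau$ attain the maximum in the definition of $M(t_*)$. By \eqref{basic},
\[
M(t_*)\leq C\gamma N(t_*)e^{-((\theta_1-\theta_0)\gamma-1)|t_*-\tau|},
\]
so $|t_*-\tau|\leq C\gamma^{-1}\log\gamma$. We blow up at $\tau$, where again $m=1$ and $\kappa=0$. By Proposition \ref{nontrivial} and $p\to1$, we have $V/\Lambda^{2s}\to E$ almost everywhere. If $\ell=\infty$ at $\tau$, then $z/M(\tau)$ converges to a nonzero affine function, by Lemma \ref{liouville}. If $\ell<\infty$ at $\tau$, it converges to a nonzero multiple of $F'(\ell-x)$, and $\inf F'>0$. Neither limit decays at infinity, whereas $M(t)=M(\tau)e^{-\theta_1\gamma|t-\tau|}$ between $\tau$ and $t_*$. So $\gamma|t_*-\tau|$ is bounded, and the first claim follows in this case too.

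The second alternative does not occur when $m=0$. Hence there is $C_0$ such that $M\geq c(\Lambda+\beta)N$ at all $t\leq0$ where $\Lambda\geq C_0\gamma$. Since $Z=v+(\beta-2\gamma)Q$ and $\beta(p-1)\leq2$, Lemma \ref{primitive} gives at these points
\[
|Z|\leq C(1+\beta/\Lambda)N\leq CM/\Lambda .
\]
At the other points $t\leq0$ we use \eqref{Mupper}. For $t>0$ we have $Z(t)=Z(0)e^{-2\gamma t}$.
\end{proof}

\begin{proposition}\label{nondeg}
If $\gamma\geq\gamma_0(s)$, every nontrivial radial solution of \eqref{LE} is radially nondegenerate.
\end{proposition}
\begin{proof}
Otherwise there is a sequence of solutions with $\gamma\to\infty$ and functions $w\not\equiv0$ such that $Pw=Vw$ in $(-\infty,0)$, $w=0$ in $[0,\infty)$ and $w=O(e^{\gamma t})$. The flux $\Omega(w,z;t)$ is constant and vanishes at $-\infty$. Therefore
\begin{equation}\label{zeroflux}
\Omega(w,z;t)=0\qquad\text{for all }t<0 .
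\end{equation}

\begin{cla}
$w/|t|^s\to0$ as $t\to0^-$.
\end{cla}
Let $w_0$ and $v_0\neq0$ be the limits of $w/|t|^s$ and $v/|t|^s$. Then $z\sim-sv_0|t|^{s-1}$. We rescale the integral in \eqref{zeroflux} by $|t|$ and let $t\to0$. By the scaled interior estimates and dominated convergence,
\[
w_0v_0\int_1^\infty\!\!\int_0^1\frac{(rr')^{s-1}(r-r')}{(r-r')^{1+2s}}\de r'\de r=0 .
\]
The integral is finite and positive, so $w_0=0$.

\begin{cla}
The distance from the modulated multiples of $z$.
\end{cla}
If there is a final gap $(a,0)$, we replace $M$ by $\max\{M,M(a)\}$ in $(a,\infty)$. This does not affect Lemma \ref{zlemma}, nor the fact that $\log M$ is $\theta_1\gamma$-Lipschitz. Let $D$ be the infimum of the numbers $D'$ for which there is a Lipschitz function $X$ with
\begin{equation}\label{defD}
X=0\ \text{ in }[-1/\Lambda(0),\infty),\qquad |X'|\leq D'\Lambda,\qquad |w-Xz|\leq D'M\quad\text{in }\R .
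\end{equation}
The choice $X=0$ shows that $D<\infty$, and $D>0$ because $w\not\equiv0$. We fix an $X$ with $D'=2D$. We shall construct another one with $D'=o(D)$, which is a contradiction.

\begin{cla}
Let $t_*\in\A$. There is a number $c_*$, equal to $0$ if $\ell<\infty$, such that
\begin{equation}\label{improved}
\frac{w-c_*z}{DM(t_*)}\to0\qquad\text{locally uniformly in }x .
\end{equation}
\end{cla}
Put $X_*:=X(t_*)$ if $\ell=\infty$ and $X_*:=0$ if $\ell<\infty$. Let $y:=(w-X_*z)/(DM(t_*))$. We have
\[
w-X_*z=\big((X-X_*)Z\big)'-X'Z+2\gamma(X-X_*)Z+(w-Xz).
\]
By \eqref{defD} and the bound $|Z|\leq CM/\Lambda$, the function $y$ is locally bounded and satisfies \eqref{tempered} uniformly, for any fixed $\theta\in(\theta_1,1)$. By Proposition \ref{nontrivial}, $V/\Lambda(t_*)^{2s}\to E$ almost everywhere in $\{x<\ell\}$. Hence $y\to y_\infty$ with $P_my_\infty=Ey_\infty$ for $x<\ell$.

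If $\ell<\infty$, then $y_\infty=0$ by Step 1 and Lemma \ref{liouville}(ii).

If $\ell=\infty$, then $y_\infty$ and $z_\infty$ solve $y''=\kappa^2y$. Let $\mathcal W:=y_\infty z_\infty'-z_\infty y_\infty'$ be their Wronskian. We pass to the limit in the identity $\Omega(y,z;t_*)=0$. To this end we split the rescaled kernel with a smooth cut-off $\chi(r/L)$, where $r=x'-x$ and $\chi=1$ near $0$.

In the far part we integrate by parts in $x$ and in $x'$, using \eqref{tempered} for $y$ and $z=Z'+2\gamma Z$. By \eqref{Kbounds}, every resulting term is $O(L^{-2s})$. For instance, the term containing $K''A_1Z$ is bounded by $C\int_{r>cL}r^{-3-2s}\,r\,r\de r$. Here the remaining exponential decay of the kernel absorbs the factor $2\gamma$, which in the new variable is $O(1/r)$ against it.

The near part converges, since we have $C^\alpha_{loc}$ convergence for some $\alpha>2s-1$. If $K_m$ is the kernel of $P_m$, we obtain
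\[
\mathcal W\int_0^\infty K_m(r)\chi(r/L)\,r\,\frac{\sinh\kappa r}{\kappa}\de r=O(L^{-2s}).
\]
Differentiating $(m^2-\kappa^2)^s=m^{2s}+2\int_0^\infty(1-\cosh\kappa r)K_m\de r$ with respect to $\kappa$, we see that the integral tends to $sE^{1-1/s}>0$ as $L\to\infty$. So $\mathcal W=0$. Since $z_\infty\not\equiv0$, $y_\infty$ is a multiple of $z_\infty$. This proves \eqref{improved}.

\medskip
For $t\in\A$, let $c(t)z$ be the $L^2$ projection of $w$ onto $z$ in the interval $[t-2/\Lambda(t),t-1/\Lambda(t)]$. By Lemma \ref{zlemma}, $c(t_*)=c_*+o(D)$. Since the points $t_*$ were arbitrary, we conclude that, uniformly in $\A$ and for every fixed $L$,
\begin{equation}\label{cslow}
c(t)-c(t')=o(D)\ \text{ if }\Lambda(t)|t-t'|\leq L,\qquad c(t)=o(D)\ \text{ if }\Lambda(t)|t|\leq L .
\end{equation}
At an endpoint of a gap we have $m=1$ and $\ell=\infty$. There $M$ is comparable to $|z|$, and $y$ is dominated by $Ce^{\theta|x|}/\omega$. So \eqref{improved} and Lemma \ref{gaps}(ii) give, uniformly in $\nu\geq\gamma$,
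\begin{equation}\label{meansw}
\mean{w}{-}{a}=(c(a)+o(D))\mean{z}{-}{a},\qquad \mean{w}{+}{b}=(c(b)+o(D))\mean{z}{+}{b}.
\end{equation}

\begin{cla}
Estimates in the gaps.
\end{cla}
In the initial gap $(-\infty,b)$, Lemma \ref{MP}(i) and \eqref{meansw} give $|w-c(b)z|\leq o(D)|z|\leq o(D)M$.

In a final gap $(a,0)$ we must have $c(a)=o(D)$. Otherwise, by \eqref{meansw}, all the means $\mean{w}{-}{a}$ would have the same strict sign, and Lemma \ref{MP}(i) would contradict Step 1. Lemma \ref{MP}(ii) then gives $|w|\leq o(D)M(a)\leq o(D)M$ in this gap.

Let $(a,b)$ be an interior gap. We may assume that $z>0$ in $[a,b]$. We write $z=z_L+z_R$, where $z_R$ solves $Pz_R=Vz_R$ in $(a,b)$, vanishes in $(-\infty,a]$ and equals $z$ in $[b,\infty)$. By Lemmas \ref{gaps}(ii) and \ref{MP}(i), $z_L$ and $z_R$ are positive in $(a,b)$. For $y\in\{w,z\}$, the fluxes $\Omega(y,z_R;t)$ and $\Omega(y,z_L;t)$ are constant in $[a,b]$. They are continuous at the endpoints because all the functions are $C^s$ there. Hence, by \eqref{zeroflux} and \eqref{kernel},
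\[
0=\Omega(y,z_R;a)+\Omega(y,z_L;b)=\sum_j\frac{\alpha_j}{\nu_j^2}\Big(\mean{z_R}{+}{a}\,\mean{y}{-}{a}-\mean{z_L}{-}{b}\,\mean{y}{+}{b}\Big)(\nu_j).
\]
The two series converge separately, and the coefficients $\mean{z_R}{+}{a}$ and $\mean{z_L}{-}{b}$ are positive. Comparing the identities for $y=w$ and $y=z$ by means of \eqref{meansw}, we get $c(a)-c(b)=o(D)$. Lemma \ref{MP}(i) now gives $|w-c(a)z|\leq o(D)z\leq o(D)M$ in $(a,b)$.

\begin{cla}
Conclusion.
\end{cla}
By Lemma \ref{gaps}(i), every component of $\A$ has length much larger than $1/\gamma$. We choose a finite subset of $\A$ containing all the endpoints of the gaps which lie in $(-\infty,0)$. We require that consecutive points not separated by a gap be at distance between $1/\Lambda$ and $3/\Lambda$. If there is no final gap, we take $-1/\Lambda(0)$ as the last point.

Let $\tilde X$ equal $0$ from the last point on, and equal $c$ at the other points of this set. Let it be affine in between and constant in the initial gap. By \eqref{improved}, \eqref{cslow} and Step 4, $\tilde X$ satisfies \eqref{defD} with $D'=o(D)$. This contradicts the definition of $D$.
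\end{proof}

\section{Characterization of the nodal set}
By Proposition \ref{simple}, the number of zeros is preserved under convergence of solutions in $C^1_{loc}$ together with uniform convergence of $v/|t|^s$ near $0$. No zero can escape to $-\infty$, since $\oV\leq Ce^{\sigma t}$ along a convergent sequence and there are no zeros in the initial gap. We first compute this number for $p=1$.

\begin{lemma}\label{sturm}
Let $p=1$ and $\gamma\geq\gamma_0(s)$. The eigenvalues $\lambda_1<\lambda_2<\dots$ of \eqref{cyl} are simple, and the $j$-th eigenfunction has exactly $j-1$ zeros in $(-\infty,0)$.
\end{lemma}
\begin{proof}
The eigenvalues are simple because $v/|t|^s$ cannot tend to $0$. So the $j$-th eigenfunction $v$ depends continuously on the real parameter $\gamma\geq\gamma_0$, and its number of zeros is independent of $\gamma$. We may therefore fix $j$ and let $\gamma\to\infty$.

Put $h:=\gamma^{-2/3}$, $t=hr$ and $\lambda_j=\Theta(0)(1+sh\mu)$. The equation becomes
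\[
\frac{P-\Theta(0)}{sh\,\Theta(0)}\,v+\frac{1-e^{2shr}}{sh}\,v=\mu e^{2shr}v .
\]
By \eqref{kernel} and \eqref{stirling}, the symbol of the first operator in the variable $r$ is increasing in $|\xi|$, is at most $C\xi^2$, and tends to $\xi^2$. The potential is increasing in $|r|$, is at most $2|r|$, and tends to $2|r|$. Hence sequences with bounded quadratic form are precompact in $L^2$. By the min-max principle, $\mu$ converges and, after normalization, $v\to y_j$ in $L^2$. Here $y_j$ is the $j$-th Dirichlet eigenfunction of $-\partial_r^2+2|r|$ in $(-\infty,0)$. It has $j-1$ interior zeros, all simple, and $y_j'(0)\neq0$. Thus $v$ has at least $j-1$ zeros.

For the opposite inequality, let $J(t):=\int_{|t|}^\infty(\tau-|t|)K(\tau)\de\tau>0$ and $g:=J*v$. Then
\begin{equation}\label{geq}
-g''=(P-\Theta(0))v=(\lambda_je^{2st}-\Theta(0))v\qquad\text{in }(-\infty,0).
\end{equation}
The kernel $J$ is concentrated on the scale $1/\gamma\ll h$, and $\int J\sim s\Theta(0)/\gamma^2$. So \eqref{geq} shows that $g/\int J\to y_j$ in $C^1_{loc}((-\infty,0])$, in the variable $r$.

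We blow up at a zero $t_*$ of $v$, which belongs to $\A$. Here $\kappa^2\geq0$, so $F>0$. Hence $\ell=\infty$ and $v_\infty$ is a nonzero multiple of $\sinh(\kappa x)/\kappa$. By \eqref{geq}, the rescaled $g$ converges in $C^1_{loc}$ to a positive multiple of $v_\infty$. Thus $g$ has a zero within distance $o(1/\gamma)$ of $t_*$, and $g'(t_*)v'(t_*)>0$. Distinct zeros of $v$ are at distance much larger than $1/\gamma$, so they give distinct zeros of $g$.

Let $t_*$ be the first zero, say with $v>0$ to its left. If $\lambda_je^{2st_*}\leq\Theta(0)$, then $g$ is convex in $(-\infty,t_*)$ and vanishes at $-\infty$. This contradicts $g'(t_*)<0$. So all the zeros lie in a bounded interval of the variable $r$.

Let $t_*$ be the last zero, say with $v>0$ to its right, and suppose that $t_*/h\to0$. Since $y_j'(0)\neq0$ and $g'(t_*)>0$, the function $g$ is increasing in $(t_*,0)$. But the limit of $v$ at $t=0$ is a positive multiple of $F(-x)$, extended by zero, which is nonincreasing. So the limit of $g$ at $t=0$ is strictly decreasing, a contradiction.

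Hence the zeros of $v$ correspond injectively to interior zeros of $y_j$, and there are at most $j-1$ of them.
\end{proof}

From now on $n$ is fixed, with $\gamma\geq\gamma_0(s)$. We denote by $\mathcal S_k(p)$ the set of pairs $(\lambda,u)$ such that $u$ is radial, has $k$ nodes, and satisfies
\[
(-\Delta)^su=\lambda|u|^{p-1}u\ \text{ in }B,\qquad u\in X^s_0(B),\qquad |u|_\infty=1,\qquad u(0)>0 .
\]
For $p>1$, the map $(\lambda,u)\mapsto\lambda^{1/(p-1)}u$ identifies $\mathcal S_k(p)$ with the set of radial solutions of \eqref{LE} which have $k$ nodes and are positive at the origin.

\begin{lemma}\label{compact}
Let $1<p_1<2^*_s-1$. The set $\{(p,\lambda,u)\,;\,1\leq p\leq p_1,\ (\lambda,u)\in\mathcal S_k(p)\}$ is compact in $\R^2\times C(\overline B)$.
\end{lemma}
\begin{proof}
Here the constants may depend on $n$, $k$ and $p_1$. Testing with $u$ gives $\lambda\geq\lambda_1$. Suppose that $\lambda\to\infty$. By Proposition \ref{simple}, $\oV\leq C$ in $(-\infty,0]$. Since $\lambda r^{2s}|u(r)|^{p-1}\leq\oV(\log r)$, the maximum of $|u|$ is attained at distance at most $C\lambda^{-1/2s}$ from the origin. By the interior H\"older estimate, $|u|\geq\frac12$ in a ball of radius $c\lambda^{-1/2s}$ around that point. Hence, by \eqref{ham} and \eqref{basic},
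\[
c\lambda^{-\gamma/s}\leq c'\lambda\int_{B_{1/e}}|u|^{p+1}\de x\leq H(-1)\leq CN(-1)^2 .
\]
It follows that $C\geq\oV(-1)\geq c\lambda^{\sigma/2s}$. This is a contradiction, because $\sigma\geq c$ for $p\leq p_1$. So $\lambda$ is bounded, and the regularity estimates give convergence along a subsequence. By Proposition \ref{simple}, the limit has $k$ nodes and is positive at the origin.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainteo}]
We choose $n_0$ so that $\gamma\geq\gamma_0(s)$ for $n\geq n_0$. By Proposition \ref{simple}, every nontrivial radial solution has finitely many nodes, does not vanish at the origin, and satisfies (ii). By Lemma \ref{sturm}, $\mathcal S_k(1)$ consists of a single pair $(\lambda_{k+1},\varphi)$.

Let $\mathcal G$ be the Green operator of $(-\Delta)^s$ in $B$. On radial continuous functions we consider the system
\[
u-\lambda\,\mathcal G(|u|^{p-1}u)=0,\qquad \int_B(u-\varphi)\varphi\de x=0 .
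\]
Since $\varphi\neq0$ almost everywhere, $p|u|^{p-1}\to1$ in every $L^q(B)$ with $q<\infty$, as $(p,u)\to(1,\varphi)$. So the derivative of the system with respect to $(\lambda,u)$ is continuous in operator norm at $(1,\lambda_{k+1},\varphi)$. It is invertible there, because $\lambda_{k+1}$ is simple. By the implicit function theorem, for $p$ near $1$ there is exactly one solution near $(\lambda_{k+1},\varphi)$, and it has $k$ nodes. By Lemma \ref{compact}, $\mathcal S_k(p)$ consists of one point for $p$ near $1$.

For this solution, let $\mu_1\leq\mu_2\leq\dots$ be the radial Dirichlet eigenvalues of $(-\Delta)^sw=\mu|u|^{p-1}w$. As $p\to1$ we have $\mu_j\to\lambda_j$. Since $\lambda$ is one of the $\mu_j$ and tends to $\lambda_{k+1}$, we get $\mu_{k+1}=\lambda<p\lambda<\mu_{k+2}$ for $p$ near $1$. So the radial Morse index is $k+1$.

By Proposition \ref{nondeg} and the implicit function theorem, every element of $\mathcal S_k(p)$ with $1<p<2^*_s-1$ lies on a unique local continuous branch. The number of nodes and the radial Morse index are constant along this branch. By Lemma \ref{compact}, the cardinality of $\mathcal S_k(p)$ is finite and locally constant in $p$. It is therefore equal to $1$ for all $p$, and (i), (iii) and (iv) follow.
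\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Let $I(u):=\frac12(u,u)_s-\frac1{p+1}\int_B|u|^{p+1}\de x$. Let $u$ minimize $I$ among the radial functions with $u^\pm\not\equiv0$ and $I'(u)[u^\pm]=0$. Such a minimizer exists and solves \eqref{LE} (see \cite[Sect. 2]{CI2}). By Theorem \ref{mainteo}, it suffices to show that its radial Morse index is at most $2$. The argument is standard.

Write $u_{a,b}:=au^+-bu^-$ for $a,b\in[\frac12,2]$. Then
\[
I(u_{a,b})=\Big(\frac{a^2}2-\frac{a^{p+1}}{p+1}\Big)|u^+|_{p+1}^{p+1}+\Big(\frac{b^2}2-\frac{b^{p+1}}{p+1}\Big)|u^-|_{p+1}^{p+1}+\frac{(a-b)^2}2(u^+,u^-)_s ,
\]
with $(u^+,u^-)_s<0$. This function has a strict maximum at $(1,1)$, with negative definite Hessian.

If the index were at least $3$, there would be a radial $\psi$ such that $I''(u)$ is negative definite on the three-dimensional span of $u^+,u^-,\psi$. Let $\chi$ be a cut-off supported near $(1,1)$, with $\chi(1,1)=1$. For small $\delta>0$, the functions $U_{a,b}:=u_{a,b}+\delta\chi(a,b)\psi$ change sign and satisfy $I(U_{a,b})<I(u)$. On the boundary of the square they coincide with $u_{a,b}$. There $I'(u_{a,b})[u^+]$ is positive for $a=\frac12$ and negative for $a=2$, and the same holds for $-I'(u_{a,b})[u^-]$ with $b$ in place of $a$. By Miranda's theorem, $I'(U_{a,b})[U_{a,b}^\pm]=0$ for some $(a,b)$. This contradicts the minimality of $u$.
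\end{proof}

\end{document}
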